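\documentclass[a4paper,10pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Ein}{\mathrm{Ein}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\sft}{\mathsf{t}}
\newcommand{\frn}{\mathfrak{n}}
\newcommand{\frm}{\mathfrak{m}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[$p$-Harmonic gauge and backreaction]{$p$-Harmonic gauge and backreaction without derivative bounds}
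\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for Lorentzian metrics obeying the null energy condition, a bound in $C^{0,\alpha}$, for any $\alpha>0$, implies a bound in $H^1$ in $p$-harmonic coordinates. As an application, we determine the backreaction of small-scale structure without any hypothesis on derivatives, symmetry, or gauge. Every limit of such metrics has square integrable Christoffel symbols in suitable coordinates, the backreaction is a superposition of null dusts, and the null, weak, dominant, and strong energy conditions pass to the limit. The null energy condition may be violated by an amount bounded in $L^1$. In this generality, every superposition of null dusts occurs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{High-frequency limits}
The Einstein tensor is not continuous under uniform convergence of Lorentzian metrics. If $g_j\to g$, the difference between $\Ein_g$ and the weak limit of $\Ein_{g_j}$ is called \textbf{backreaction}. It acts on $g$ like an additional kind of matter, and one would like to know which kinds are possible.

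Isaacson \cite{Is} and Choquet-Bruhat \cite{CB} found that gravitational waves of high frequency produce null dust. Burnett \cite{Bu} recast their expansions in terms of weak limits and conjectured that vacuum spacetimes always produce massless Vlasov matter. Green--Wald \cite{GW} allowed for matter obeying the weak energy condition. Assuming that $\partial g_j$ is uniformly bounded and that $g$ is smooth, they proved that backreaction is trace-free and obeys the weak energy condition, so that it cannot imitate dark matter or dark energy. The hypotheses of their framework were contested by Buchert et al.~\cite{Buchert}. Under bounds on derivatives, Burnett's conjecture was proved in $\mathrm{U}(1)$ symmetry by Huneau--Luk \cite{HL1}, see also Guerra--Teixeira da Costa \cite{GdC}, and in generalized wave coordinates by Huneau--Luk \cite{HL2}. Luk--Rodnianski \cite[\S1.1.1]{LR} asked what happens if $\partial g_j$ is merely bounded in $L^2$, so that it may concentrate. They answered this for spacetimes with angular regularity in a double null gauge. For torus symmetry, see Le Floch--LeFloch \cite{LL}.

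All these theorems work with derivatives that are controlled in a given gauge. This is a real restriction. In four dimensions, a body of mass $m$ and radius $r$ contributes about $m/r$ to the metric but $m/r^2$ to its gradient, and a change of coordinates close to the identity in $C^1$ can make the gradient arbitrarily large. To our knowledge it has remained open, even in vacuum, whether backreaction is still radiation when no derivative is controlled.

A related question is whether the energy conditions survive such limits. In Riemannian geometry, lower bounds on scalar curvature are preserved under uniform convergence by a theorem of Gromov \cite{Gr}, see also Bamler \cite{Ba}. Mondino--Ryborz--S\"amann \cite{MRS} recently proved a synthetic counterpart for the strong energy condition. We know of no such result for the weak or the dominant energy condition of spacetimes.

In this note, we answer both questions for sequences that are bounded in a H\"older norm of arbitrarily small exponent.

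\subsection{An a priori estimate in $p$-harmonic gauge}
Our tool is the gauge recently introduced by Braun \cite{Br}. For $p<1$, the $p$-wave operator of Mondino--Suhr \cite{MS} is elliptic on functions with timelike differential, as observed by Beran et al.~\cite{Beran}. Braun noticed that such functions suffice to form a chart, and that this chart is one derivative smoother than the metric in the H\"older scale. We call a $C^1$-chart \textbf{$p$-harmonic} if, after a linear transformation, its components have timelike differentials and solve the $p$-wave equation; see \S\ref{sub:gauge}.

From now on, $n\geq3$ is the spacetime dimension, $M\subset\R^n$ is open, and $\alpha\in(0,1)$ and $p<1$ are fixed. Our results are local, so nothing is lost by working in a chart. We write $\eta=\mathrm{diag}(-1,1,\dots,1)$, $\vert\cdot\vert$ for Euclidean norms, and $S\cdot\varphi=S_{\mu\nu}\varphi^{\mu\nu}$. We fix a basis $\omega^1,\dots,\omega^n$ of covectors that are future-directed timelike for $\eta$ and regard them as linear functions. The scalar curvature is $R_g$, and $\Ric^\circ_g:=\Ric_g-R_g\,g/n$. The failure of the null energy condition is measured by
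\[
\frn_g:=\max\{-\Ric_g(v,v): g(v,v)=0,\ \vert v\vert\leq1\}\geq0.
\]

Our first result is an inequality of Caccioppoli type.

\begin{theorem}[A priori estimate]\label{thm:est}
There are $\eps_0,C>0$, depending only on $n$, $\alpha$, $p$, and the $\omega^i$, with the following property. Let $g$ be a smooth Lorentzian metric on $\overline B_1$ with $\Vert g-\eta\Vert_{C^{0,\alpha}(\overline B_1)}\leq\eps_0$ for which $\omega^1,\dots,\omega^n$ are $p$-harmonic. Then
\[
\int_{B_{1/2}}\big[\vert\partial g\vert^2+\vert\Ric^\circ_g\vert\big]\dd x\leq C\int_{B_1}\big[\vert g-\eta\vert+\frn_g\big]\dd x.
\]
\end{theorem}

The choice of gauge is essential. The coordinates $u,v,y$ are wave coordinates for the flat metric $-f(u)\dd u\dd v+\vert\rmd y\vert^2$, whatever the positive function $f$. Thus the estimate fails in wave coordinates, even for Minkowski spacetime.

\begin{definition}[Admissible sequence]\label{def:adm}
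A sequence $(g_j)$ of smooth Lorentzian metrics on $M$ is \textbf{admissible} if it is bounded in $C^{0,\alpha}_\loc$, it converges locally uniformly to a Lorentzian metric $g$, and $(\frn_{g_j})$ is bounded in $L^1_\loc$.
\end{definition}

The last requirement is automatic in vacuum and under each of the usual energy conditions, with any cosmological constant. A priori, the limit is merely H\"older continuous and has no curvature. Our second result places it in the class of Geroch--Traschen \cite{GT}, where curvature is defined weakly, cf.~\S\ref{sub:weak}.

\begin{theorem}[Regularity of limits]\label{thm:reg}
Let $g$ be the limit of an admissible sequence. Then the $p$-harmonic charts of $g$ form an atlas of class $C^{1,\alpha}_\loc\cap H^2_\loc$, and $g$ is of class $C^{0,\alpha}_\loc\cap H^1_\loc$ in each of them. If $g$ is of class $H^1_\loc$ in the identity chart, then this chart is compatible with that atlas.
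\end{theorem}

The curvature of a limit is always understood with respect to this atlas. For smooth $g$, it is the classical one.

\subsection{Backreaction}
A \textbf{radiation tensor} for $g$ is a tensor-valued measure of the form
\begin{equation}\label{eq:rad}
\sft(\varphi)=\int\varphi^{\mu\nu}(x)\,\zeta_\mu\zeta_\nu\dd\frm(x,\zeta),
\end{equation}
where $\frm$ is a nonnegative Radon measure on the set of pairs $(x,\zeta)$ such that $x\in M$, $\vert\zeta\vert=1$, and $\zeta$ is a null covector for $g(x)$. In other words, $\sft$ is a superposition of null dusts. It is trace-free and positive semidefinite.

\begin{theorem}[Backreaction is radiation]\label{thm:back}
Let $(g_j)$ be admissible with limit $g$. Then $(\Ric^\circ_{g_j})$ is bounded in $L^1_\loc$ and $\Ric^\circ_g$ is a Radon measure. There is a radiation tensor $\sft$ such that, along a subsequence,
\begin{align}
\lim_{j\to\infty}\int_M\Ric^\circ_{g_j}\cdot\varphi\dd\vol_{g_j}&=\langle\Ric^\circ_g,\varphi\rangle-\sft(\varphi),\label{eq:tf}\\
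\lim_{j\to\infty}\int_M R_{g_j}\,f\dd\vol_{g_j}&=\langle R_g,f\rangle\label{eq:scal}
\end{align}
for every continuous compactly supported symmetric tensor field $\varphi$ and every $f\in C^1_{\mathrm c}(M)$.

Suppose in addition that all $g_j$ obey the weak energy condition, or that all obey the strong one, or more generally that $(R_{g_j})$ is bounded in $L^1_\loc$. Then along this subsequence $\Ein_{g_j}\vol_{g_j}$ converges weakly to a measure $T$, and
\[
\Ein_g=T+\sft.
\]
\end{theorem}

This contains the conclusion of Green--Wald. It needs no bound on derivatives, allows for concentration, and does not ask the limit to be smooth. It is also a complete description, as the following converse shows.

\begin{theorem}[Every radiation tensor occurs]\label{thm:conv}
Let $n\geq4$, let $g$ be smooth, and let $\sft$ be a radiation tensor for $g$. Then there is an admissible sequence, with Ricci tensors bounded in $L^1_\loc$, such that $\Ein_{g_j}\vol_{g_j}$ converges weakly to $\Ein_g\vol_g-\sft$.
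\end{theorem}

\begin{corollary}[Limits of vacuum spacetimes]\label{cor:vac}
Let smooth Ricci-flat metrics be bounded in $C^{0,\alpha}_\loc$ and converge locally uniformly to a Lorentzian metric $g$. Then $\Ric_g$ is a radiation tensor. In particular, if $g$ is smooth, then $R_g=0$ and $\Ric_g(v,v)\geq0$ for all vectors $v$, including spacelike ones.
\end{corollary}

Our last result concerns the energy conditions, whose weak form is recalled in \S\ref{sub:weak}.

\begin{theorem}[Closedness of the energy conditions]\label{thm:closed}
Let smooth Lorentzian metrics $g_j$ be bounded in $C^{0,\alpha}_\loc$ and converge locally uniformly to a Lorentzian metric $g$. If all $g_j$ obey the null, weak, dominant, or strong energy condition with a fixed cosmological constant, then $g$ obeys the same condition.
\end{theorem}

The proof of Theorem \ref{thm:est} rests on a division of labor. The $p$-harmonic condition controls the pure gauge part of the metric. The energy condition, tested with finitely many null vector fields, controls the gravitational waves, by the positivity of their energy \cite{Is}. The remainder solves an elliptic system with data in $L^1$, and it is small because the metric is small in a H\"older norm. That an energy condition makes the matter negligible against small test fields is an idea of Green--Wald \cite{GW}. To pass to the limit we use the defect measures of Tartar \cite{Ta} and G\'erard \cite{Ge}, which were brought to this problem by Huneau--Luk \cite{HL1}.

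\subsection{Remarks}
\begin{enumerate}[label=\arabic*.]
\item Uniform closeness to $\eta$ does not suffice for a bound in $H^1$, cf.~Proposition \ref{prop:cone}. We do not know whether the H\"older bound can be dropped from Theorem \ref{thm:closed}.
\item We do not prove the transport equation for $\frm$ that appears in Burnett's conjecture. By Theorem \ref{thm:conv}, no such equation holds for general admissible sequences. Whether it holds in the setting of Corollary \ref{cor:vac} is left open.
\item Backreaction vanishes exactly when the convergence is strong in $H^1$ in $p$-harmonic gauge. This is always the case if $n=3$, cf.~Proposition \ref{prop:limit}.
\item Christodoulou's version of strong cosmic censorship \cite{Ch} forbids extensions with square integrable Christoffel symbols. By Theorem \ref{thm:reg}, any H\"older extension that is the limit of an admissible sequence has this regularity in its $p$-harmonic atlas.
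\end{enumerate}

\section{Weak curvature and $p$-harmonic charts}

\subsection{Weak curvature}\label{sub:weak}
For a symmetric matrix $G$ of Lorentzian signature and an array $Y_{\kappa\mu\nu}$ symmetric in $\mu$ and $\nu$, set
\begin{align*}
\Gamma^\kappa_{\mu\nu}&:=\tfrac12\,G^{\kappa\lambda}\,(Y_{\mu\nu\lambda}+Y_{\nu\mu\lambda}-Y_{\lambda\mu\nu}),\\
P^\kappa_{\mu\nu}(G,Y)&:=\Gamma^\kappa_{\mu\nu}-\tfrac12\,(\delta^\kappa_\mu\,\Gamma^\lambda_{\lambda\nu}+\delta^\kappa_\nu\,\Gamma^\lambda_{\lambda\mu}),\\
Q_{\mu\nu}(G,Y)&:=\Gamma^\kappa_{\kappa\lambda}\,\Gamma^\lambda_{\mu\nu}-\Gamma^\kappa_{\mu\lambda}\,\Gamma^\lambda_{\nu\kappa}.
\end{align*}
Thus $P$ is linear and $Q$ is quadratic in $Y$, with coefficients smooth in $G$. A smooth metric satisfies $\Ric_g=\partial_\kappa[P^\kappa(g,\partial g)]+Q(g,\partial g)$.

A \textbf{test field} is a compactly supported symmetric contravariant $2$-tensor field of class $C^0\cap H^1$. For a metric $g$ of class $C^0\cap H^1_\loc$ and a test field $\psi$, let
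\begin{equation}\label{eq:weak}
\calR_g(\psi):=\int\big[-P^\kappa(g,\partial g)\cdot\partial_\kappa\psi+Q(g,\partial g)\cdot\psi\big]\dd x.
\end{equation}
For smooth $g$ this equals $\int\Ric_g\cdot\psi\dd x$. In general, we define
\[
\langle\Ric_g,\varphi\rangle:=\calR_g(\vert\!\det g\vert^{1/2}\varphi).
\]
Replacing $\varphi$ by $fg^{-1}$, by $\varphi-(g\cdot\varphi)\,g^{-1}/n$, and by $\varphi-(g\cdot\varphi)\,g^{-1}/2$ defines $R_g$, $\Ric^\circ_g$, and $\Ein_g$, respectively. The expression \eqref{eq:weak} is continuous under convergence of $g$ and $\psi$ in $C^0\cap H^1$. By mollification, these definitions are therefore invariant under changes of coordinates of class $C^1\cap H^2_\loc$; cf.~\cite{GT,LM}.

Fix $\Lambda\in\R$. Below, $f\geq0$ has compact support, and $f$, $X$, and $X'$ range over functions and vector fields of class $C^0\cap H^1_\loc$. The \textbf{null energy condition} asks that $\langle\Ric_g,fX\otimes X\rangle\geq0$ for null $X$. The \textbf{strong} and the \textbf{weak} one ask the same of $\Ric_g-2\Lambda g/(n-2)$ and $\Ein_g+\Lambda g$, respectively, for causal $X$. The \textbf{dominant} one asks that
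\[
\langle\Ein_g+\Lambda g,f\,(X\otimes X'+X'\otimes X)\rangle\geq0
\]
whenever $X$ and $X'$ lie in the same half of the closed light cone at every point. For smooth metrics these are the usual pointwise conditions, and each implies the first.

\subsection{$p$-Harmonic charts}\label{sub:gauge}
For a $G$-timelike covector $\omega$, write $\vert\omega\vert_G^2:=-G^{-1}(\omega,\omega)$ and
\[
a^\kappa(G,\omega):=\vert\!\det G\vert^{1/2}\,\vert\omega\vert_G^{p-2}\,G^{\kappa\lambda}\omega_\lambda.
\]
A $C^1$-function $\tau$ with timelike differential is \textbf{$p$-harmonic} if $\partial_\kappa[a^\kappa(g,\rmd\tau)]=0$ weakly. We use three facts from \cite[\S\S2, 4, 6]{Br}.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} The matrix $A(G,\omega):=\partial_\omega a(G,\omega)$ is positive definite. It is given by
\[
A(G,\omega)(\zeta,\zeta)=\vert\!\det G\vert^{1/2}\,\vert\omega\vert_G^{p-2}\,\big[(2-p)\,\vert\omega\vert_G^{-2}\,G^{-1}(\omega,\zeta)^2+G^{-1}(\zeta,\zeta)\big].
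\]
\item\label{F2} If $g\in C^{k,\alpha}_\loc$, where $k\geq0$ is an integer, then $p$-harmonic functions are of class $C^{k+1,\alpha}_\loc$.
\item\label{F3} Being $p$-harmonic is invariant under $C^1$-changes of coordinates.
\end{enumerate}

The next lemma is a uniform version of the existence theorem in \cite[\S5]{Br}.

\begin{lemma}[Uniform charts]\label{lem:chart}
There are $\eps_1,C>0$ with the following property. Let $g$ be smooth with $\eps:=\Vert g-\eta\Vert_{C^{0,\alpha}(\overline B_2)}\leq\eps_1$. Then there is a smooth diffeomorphism $\Phi$ from $B_2$ onto an open set containing $\overline B_1$ such that every $\omega^i\circ\Phi$ is $p$-harmonic and
\[
\Vert\Phi-\Id\Vert_{C^{1,\alpha}(\overline B_2)}+\Vert\Phi_*g-\eta\Vert_{C^{0,\alpha}(\overline B_1)}\leq C\eps.
\]
\end{lemma}

\begin{proof}
Fix $i$ and set $A:=A(\eta,\omega^i)$. For small $u\in C^{1,\alpha}(\overline B_2)$, let
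\[
N(u):=a(g,\omega^i+\rmd u)-a(\eta,\omega^i)-A\,\rmd u.
\]
Then $\Vert N(0)\Vert_{C^{0,\alpha}}\leq C\eps$. On the ball of small radius $\delta$ in $C^{1,\alpha}$, the map $N$ is Lipschitz into $C^{0,\alpha}$ with constant $C(\eps+\delta)$. Send $u$ to the solution $u'$ of
\[
\mathrm{div}(A\,\rmd u')=-\mathrm{div}\,N(u)\quad\text{in }B_2,\qquad u'=0\quad\text{on }\partial B_2.
\]
By \ref{F1} and the global Schauder theory in divergence form \cite[Thms.~8.33, 8.34]{GilT}, this is a contraction of a ball of radius $C\eps$ in $C^{1,\alpha}(\overline B_2)$ if $\eps_1$ is small. Let $u^i$ be its fixed point. Then $\omega^i+u^i$ is $p$-harmonic, and it is smooth in $B_2$ by \ref{F2}.

Define $\Phi$ by $\omega^i\circ\Phi=\omega^i+u^i$ for all $i$. It is $C\eps$-close to the identity in $C^{1,\alpha}$, which implies the remaining claims.
\end{proof}

The following is a variant of the difference quotient argument in \cite[\S4]{Br}.

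\begin{lemma}[Second derivatives]\label{lem:H2}
If $g\in C^{0,\alpha}_\loc\cap H^1_\loc$, every $p$-harmonic function $\tau$ is of class $C^{1,\alpha}_\loc\cap H^2_\loc$.
\end{lemma}

\begin{proof}
By \ref{F2}, $\tau\in C^{1,\alpha}_\loc$. On a small ball, $\rmd\tau$ thus takes values in a compact convex set of covectors that are timelike at all points of the ball. By \ref{F1}, a difference quotient $z$ of $\tau$ solves $\mathrm{div}(b\,\rmd z+F)=0$. Here $b$ is bounded and uniformly elliptic, and $\vert F\vert$ is at most a constant times the modulus of the corresponding difference quotient of $g$. Hence $z$ and $F$ are bounded in $L^2_\loc$, uniformly in the step size. Testing with $\chi^2z$, for a cutoff function $\chi$, bounds $\chi\,\rmd z$ in $L^2$.
\end{proof}

We record two further tools. First, Gram--Schmidt orthonormalization gives matrices $E(G)$, depending smoothly on $G$ near $\eta$, with $E(G)^\top G\,E(G)=\eta$ and $E(\eta)=\Id$.

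Second, let $b$ be a smooth, real, even function on $\R^n\setminus\{0\}$ that is homogeneous of degree zero. The Fourier multiplier $b(D)$ is bounded on $L^2$ and commutes with derivatives. It is a multiple of the identity plus a singular integral whose kernel is smooth, homogeneous of degree $-n$, and of mean zero on spheres \cite[Ch.~III, \S3]{St}. Consequently, for $\beta\in(0,1)$ and $k$ supported in $B_1$, the function $b(D)k$ is continuous and
\begin{equation}\label{eq:CZ}
\Vert b(D)k\Vert_{L^\infty}\leq C\,\Vert k\Vert_{C^{0,\beta}}.
\end{equation}

\section{Some auxiliary identities}

Let $G$ be so close to $\eta$ that all $\omega^i$ are $G$-timelike. For a covector $\zeta$ and a real symmetric matrix $H$, we consider the symbols
\begin{align*}
\sigma_G(\zeta)H&:=\zeta_\kappa P^\kappa(G,\zeta\otimes H),\\
q_G(\zeta,H)&:=Q(G,\zeta\otimes H),\\
\gamma^i_G(\zeta)H&:=\zeta_\kappa\,\partial_Ga^\kappa(G,\omega^i)H.
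\end{align*}
They describe the linearized Ricci tensor, the quadratic part of the Ricci tensor, and the linearized gauge condition. We write $\sigma^\circ_G(\zeta)H$ for the $G$-trace-free part of the first. In this section, indices are raised and brackets $\langle\cdot,\cdot\rangle$ are formed with $G$.

\begin{lemma}[Plane waves]\label{lem:alg}
Let $\zeta\neq0$ and $\sigma^\circ_G(\zeta)H=0$. Set
\[
e=e_G(\zeta,H):=\tfrac14\big[\langle H,H\rangle-\tfrac12(\mathrm{tr}_GH)^2\big]
\]
if $\zeta$ is null, and $e:=0$ otherwise. Then the following hold.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item\label{A1} We have $\sigma_G(\zeta)H=0$.
\item\label{A2} We have $q_G(\zeta,H)=-e\,\zeta\otimes\zeta$ and $e\geq0$. If $n=3$, then $e=0$.
\item\label{A3} If $e=0$ and $\gamma^i_G(\zeta)H=0$ for all $i$, then $H=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Abbreviate $\theta:=\mathrm{tr}_GH$, $w_\nu:=\zeta^\mu H_{\mu\nu}$, and $\sigma:=\sigma_G(\zeta)H$. For $Y=\zeta\otimes H$ we have
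\[
2\Gamma^\kappa_{\mu\nu}=\zeta_\mu H^\kappa_\nu+\zeta_\nu H^\kappa_\mu-\zeta^\kappa H_{\mu\nu},\qquad 2\Gamma^\lambda_{\lambda\nu}=\theta\,\zeta_\nu.
\]
Therefore
\begin{equation}\label{eq:sigma}
2\sigma=\zeta\otimes w+w\otimes\zeta-\langle\zeta,\zeta\rangle\,H-\theta\,\zeta\otimes\zeta.
\end{equation}

\ref{A1} Contracting \eqref{eq:sigma} gives $\zeta^\mu\sigma_{\mu\nu}=\frac12(\mathrm{tr}_G\sigma)\,\zeta_\nu$. By hypothesis, $\sigma=cG$ for some $c\in\R$. Hence $c=nc/2$, so $c=0$.

\ref{A2} Suppose $\zeta$ is not null. By \eqref{eq:sigma} and \ref{A1}, there is a covector $v$ with
\begin{equation}\label{eq:pure}
H=\zeta\otimes v+v\otimes\zeta.
\end{equation}
Then $\Gamma^\kappa_{\mu\nu}=v^\kappa\zeta_\mu\zeta_\nu$. Both terms of $Q$ equal $\langle v,\zeta\rangle^2\,\zeta\otimes\zeta$, so $q_G(\zeta,H)=0$.

Suppose $\zeta$ is null. Then \eqref{eq:sigma} and \ref{A1} give $w=\theta\zeta/2$, and we compute
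\begin{align*}
4\,\Gamma^\kappa_{\kappa\lambda}\Gamma^\lambda_{\mu\nu}&=\theta\,(\zeta_\mu w_\nu+\zeta_\nu w_\mu)=\theta^2\,\zeta_\mu\zeta_\nu,\\
4\,\Gamma^\kappa_{\mu\lambda}\Gamma^\lambda_{\nu\kappa}&=\langle H,H\rangle\,\zeta_\mu\zeta_\nu+2\,w_\mu w_\nu=\big[\langle H,H\rangle+\tfrac12\theta^2\big]\,\zeta_\mu\zeta_\nu.
\end{align*}
This is the claimed formula. Complete $L:=G^{-1}\zeta$ to a null frame $L,\underline L,e_1,\dots,e_{n-2}$ with $G(L,\underline L)=-1$, and set $H_{AB}:=H(e_A,e_B)$. The identity $w=\theta\zeta/2$ means
\[
H(L,L)=H(L,e_A)=0,\qquad H(L,\underline L)=-\theta/2.
\]
It follows that $\sum_AH_{AA}=0$ and $4e=\sum_{A,B}H_{AB}^2$. Hence $e\geq0$, with equality if $n=3$.

\ref{A3} If $\zeta$ is null and $e=0$, then $H$ vanishes on the kernel of $\zeta$, which is spanned by $L$ and the $e_A$. Thus \eqref{eq:pure} holds in all cases. Writing $\omega=\omega^i$, differentiation of $a$ gives
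\[
\gamma^i_G(\zeta)H=\vert\!\det G\vert^{1/2}\,\vert\omega\vert_G^{p-2}\Big[\frac\theta2\,\langle\zeta,\omega\rangle+\frac{p-2}{2\,\vert\omega\vert_G^2}\,H^{\mu\nu}\omega_\mu\omega_\nu\,\langle\zeta,\omega\rangle-H^{\mu\nu}\zeta_\mu\omega_\nu\Big].
\]
Inserting \eqref{eq:pure} and comparing with \ref{F1},
\[
\gamma^i_G(\zeta)H=-A(G,\omega^i)(\zeta,\zeta)\,\langle v,\omega^i\rangle.
\]
The first factor is positive, even for null $\zeta$. Since the $\omega^i$ form a basis, $v=0$.
\end{proof}

\section{The a priori estimate}

A quadratic form that vanishes on all null vectors of $\eta$ is a multiple of $\eta$. We may therefore fix $\eta$-null vectors $v_1,\dots,v_N$ whose squares $v_a\otimes v_a$ span the trace-free symmetric tensors. No covector $\zeta\neq0$ annihilates all of them, because $\zeta\otimes\zeta$ is not a multiple of $\eta$. The vectors $E(G)v_a$ are $G$-null. We set
\begin{align*}
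Z(G)&:=\sum_{a=1}^NE(G)v_a\otimes E(G)v_a,\\
W_G(Y)&:=P^\kappa(G,Y)\cdot\partial_GZ(G)Y_\kappa-Q(G,Y)\cdot Z(G).
\end{align*}
The quadratic form $W_\eta$ will play the role of the gravitational energy.

\begin{lemma}[Coercivity]\label{lem:coer}
There are $c,K>0$ such that for all $\zeta\neq0$ and all real symmetric $H$,
\[
c\,\vert\zeta\vert^2\,\vert H\vert^2\leq W_\eta(\zeta\otimes H)+K\,\vert\zeta\vert^{-2}\,\vert\sigma^\circ_\eta(\zeta)H\vert^2+K\sum_{i=1}^n\vert\gamma^i_\eta(\zeta)H\vert^2.
\]
\end{lemma}

\begin{proof}
By homogeneity we may assume $\vert\zeta\vert=\vert H\vert=1$. At a point of this compact set where the last two terms vanish, Lemma \ref{lem:alg} gives $e>0$ and
\[
W_\eta(\zeta\otimes H)=\sigma_\eta(\zeta)H\cdot\partial_GZ(\eta)H-q_\eta(\zeta,H)\cdot Z(\eta)=e\sum_a\zeta(v_a)^2>0.
\]
Hence the open sets on which the right-hand side is positive increase with $K$ and cover the compact set. One of them contains it.
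\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:est}]
The constants $c$ and $C$ below do not depend on $\eps_0$, provided the latter is small. Set $h:=g-\eta$ and
\[
\Theta(B):=\int_B\big[\vert\partial h\vert^2+\vert\Ric^\circ_g\vert\big]\dd x,\qquad D:=\int_{B_1}\big[\vert h\vert+\frn_g\big]\dd x.
\]
We write $\calO$ for any quantity of modulus at most $C\,[\eps_0\,\Theta(B_1)+D]$. Norms of $h$ are taken over $B_1$. Since $\Vert h\Vert_{L^2}^2\leq\eps_0D$, each of
\[
\Vert h\Vert_{L^2}^2,\qquad\Vert h\Vert_{L^2}\Vert\partial h\Vert_{L^2},\qquad\eps_0\,\Vert\partial h\Vert_{L^2}^2
\]
is of this type. Fix $\chi\in C^\infty_{\mathrm c}(B_1;[0,1])$ with $\chi=1$ on $B_{1/2}$, and let $k:=\chi h$.

\emph{Step 1. Energy.} The numbers $\Ric_g(E(g)v_a,E(g)v_a)$ determine $\Ric^\circ_g$, and each is at least $-C\frn_g$. Therefore
\[
c\,\vert\Ric^\circ_g\vert\leq\Ric_g\cdot Z(g)+C\frn_g.
\]
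By \eqref{eq:weak},
\[
\int\chi^2\,\Ric_g\cdot Z(g)\dd x=-\int\partial_\kappa(\chi^2)\,P^\kappa(g,\partial h)\cdot Z(g)\dd x-\int\chi^2\,W_g(\partial h)\dd x.
\]
In the first integral on the right, replacing $g$ by $\eta$ costs $C\int\vert h\vert\vert\partial h\vert\dd x=\calO$. The resulting integral is linear in $\partial h$ with fixed smooth coefficients, so it is at most $C\int\vert h\vert\dd x$ after an integration by parts. In the second integral, replacing $W_g$ by $W_\eta$ and then $\chi\,\partial h$ by $\partial k$ costs $\calO$. Thus
\begin{equation}\label{eq:energy}
c\int\chi^2\,\vert\Ric^\circ_g\vert\dd x+\int W_\eta(\partial k)\dd x\leq\calO.
\end{equation}

\emph{Step 2. Gauge.} Since $\omega^i$ is $p$-harmonic, $\partial_Ga^\kappa(g,\omega^i)\,\partial_\kappa h=0$. Hence
\[
\big\vert\partial_Ga^\kappa(\eta,\omega^i)\,\partial_\kappa k\big\vert\leq C\,\big[\eps_0\,\vert\partial h\vert+\vert h\vert\big].
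\]
Let $\mathcal F$ be the unitary Fourier transform. By Plancherel's theorem,
\begin{equation}\label{eq:gauge}
\sum_i\int\vert\gamma^i_\eta(\zeta)\,\mathcal Fk\vert^2\dd\zeta=\calO.
\end{equation}

\emph{Step 3. The elliptic part.} We claim that
\begin{equation}\label{eq:off}
J:=\int\vert\zeta\vert^{-2}\,\vert\sigma^\circ_\eta(\zeta)\,\mathcal Fk\vert^2\dd\zeta=\calO.
\end{equation}
Define a real symmetric matrix field $u$ by $\mathcal Fu=\vert\zeta\vert^{-2}\sigma^\circ_\eta(\zeta)\,\mathcal Fk$. By \eqref{eq:CZ} and Plancherel's theorem,
\[
\Vert u\Vert_{L^\infty}\leq C\eps_0,\qquad\Vert u\Vert_{L^2}\leq C\,\Vert h\Vert_{L^2},\qquad\Vert\partial u\Vert_{L^2}\leq C\,\Vert h\Vert_{H^1}.
\]
The first of these bounds is where H\"older continuity enters.

Since $\eta^{-1}=\eta$ as matrices, taking the trace-free part is the Euclidean orthogonal projection onto $\eta^\perp$. It follows that $\eta\cdot u=0$ and
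\[
J=\int P^\kappa(\eta,\partial k)\cdot\partial_\kappa u\dd x=\int P^\kappa(\eta,\partial h)\cdot\partial_\kappa(\chi u)\dd x+\calO.
\]
Here we used that the two integrands differ by at most $C\,[\vert h\vert\vert\partial u\vert+\vert\partial h\vert\vert u\vert]$ on $B_1$.

Consider the test field
\[
\psi:=\chi u-\frac1n\,\chi\,(g\cdot u)\,g^{-1}=\chi u-\frac1n\,\chi\,(h\cdot u)\,g^{-1}.
\]
It satisfies $g\cdot\psi=0$, $\vert\psi\vert\leq C\eps_0$, and $\Vert\partial(\psi-\chi u)\Vert_{L^2}\leq C\eps_0\Vert h\Vert_{H^1}$. Thus, by \eqref{eq:weak},
\[
J=\int P^\kappa(g,\partial h)\cdot\partial_\kappa\psi\dd x+\calO=\int\big[Q(g,\partial h)-\Ric^\circ_g\big]\cdot\psi\dd x+\calO.
\]
The last integral is at most $C\eps_0\,\Theta(B_1)$ in modulus. This proves \eqref{eq:off}.

\emph{Step 4. Combination.} Apply Lemma \ref{lem:coer} to the real and the imaginary part of $\mathcal Fk(\zeta)$, add, and integrate over $\zeta$. With \eqref{eq:gauge} and \eqref{eq:off}, this gives
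\[
c\,\Vert\partial k\Vert_{L^2}^2\leq\int W_\eta(\partial k)\dd x+\calO.
\]
Together with \eqref{eq:energy}, we obtain
\begin{equation}\label{eq:almost}
\Theta(B_{1/2})\leq C\eps_0\,\Theta(B_1)+CD.
\end{equation}

\emph{Step 5. Absorption.} We conclude by the covering argument of Simon \cite{Si}. If $B_r(x)\subset B_1$, the matrix field $g(x+r\,\cdot)$ satisfies the hypotheses of the theorem as well. Applying \eqref{eq:almost} to it yields
\begin{equation}\label{eq:scaled}
\Theta(B_{r/2}(x))\leq C\eps_0\,\Theta(B_r(x))+Cr^{-2}D.
\end{equation}
Let $S$ be the supremum of $r^2\,\Theta(B_{r/2}(x))$ over all balls $B_r(x)\subset B_1$. It is finite because $g$ is smooth on $\overline B_1$. Given such a ball, cover $B_{r/2}(x)$ by at most $C$ balls $B_{r/8}(y)$ with $y\in B_{r/2}(x)$. As $B_{r/2}(y)\subset B_1$, we have $r^2\,\Theta(B_{r/4}(y))\leq4S$. Applying \eqref{eq:scaled} to the balls $B_{r/4}(y)$ and summing gives $S\leq C\eps_0S+CD$. For small $\eps_0$ we conclude that $\Theta(B_{1/2})\leq S\leq CD$.
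\end{proof}

\section{Limits of admissible sequences}

Let $(g_j)$ be admissible with limit $g$, and let $x_0\in M$. We make an affine change of coordinates and multiply all metrics by a constant so that $x_0=0$ and $g(0)=\eta$. If the dilation factor is large, then $\overline B_2\subset M$ and $\Vert g_j-\eta\Vert_{C^{0,\alpha}(\overline B_2)}$ is as small as we wish for all large $j$.

Let $\Phi_j$ be the charts from Lemma \ref{lem:chart}, and set $\hat g_j:=(\Phi_j)_*g_j$. By \ref{F3}, Theorem \ref{thm:est} applies to $\hat g_j$. As the charts are uniformly bi-Lipschitz, the integrals of $\frn_{\hat g_j}$ over $B_1$ are bounded. Hence, after discarding finitely many $j$,
\begin{equation}\label{eq:bound}
\sup_j\int_{B_{1/2}}\big[\vert\partial\hat g_j\vert^2+\vert\Ric^\circ_{\hat g_j}\vert\big]\dd x<\infty.
\end{equation}

Along a subsequence, $\Phi_j$ converges in $C^1$ to a $C^{1,\alpha}$-diffeomorphism $\Phi$. The $p$-wave equation passes to this limit, so $\Phi$ is a $p$-harmonic chart for $g$. The metrics $\hat g_j$ converge to $\hat g:=\Phi_*g$ uniformly on $B_1$. By interpolation they converge in $C^{0,\alpha/2}$, and by \eqref{eq:bound} they converge weakly in $H^1(B_{1/2})$. We may assume $\Phi(0)\in B_{1/4}$.

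\subsection{Proof of Theorem \ref{thm:reg}}
We have just found, around every point, a $p$-harmonic chart $\Phi$ in which $g$ is of class $C^{0,\alpha}\cap H^1$. Let $\Phi'$ be any other $p$-harmonic chart. By \ref{F3} and Lemma \ref{lem:H2}, the $C^1$-diffeomorphism $\Phi'\circ\Phi^{-1}$ is of class $C^{1,\alpha}_\loc\cap H^2_\loc$. By the chain rule, so is its inverse, and $\Phi'_*g$ is of class $C^{0,\alpha}_\loc\cap H^1_\loc$. If $g$ is of class $H^1_\loc$ in the identity chart, the same argument applies with the identity in place of $\Phi$.\qed

\subsection{The defect measure}
We use the theorem of Tartar \cite[Thm.~1.1]{Ta} and G\'erard \cite[Thm.~1]{Ge} in the following form.

\begin{lemma}[Defect measures]\label{lem:H}
Let $V$ be a finite-dimensional Euclidean space. Let $k_j\rightharpoonup0$ in $H^1(\R^n;V)$, with supports in a fixed compact set. Then there are a subsequence and a finite measure $\pi\geq0$ on the set of triples $(x,\zeta,H)\in\R^n\times\R^n\times V$ with $\vert\zeta\vert=\vert H\vert=1$ such that
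\[
\lim_{j\to\infty}\int f\,\partial_\kappa k_j^s\;\partial_\lambda\big[b(D)k_j^{s'}\big]\dd x=\int f(x)\,b(\zeta)\,\zeta_\kappa\zeta_\lambda\,H^sH^{s'}\dd\pi
\]
for all components $s,s'$, all $f\in C_{\mathrm c}(\R^n)$, and all $b$ as in \eqref{eq:CZ}.
\end{lemma}

To obtain this form, take the microlocal defect measure of $(-\Delta)^{1/2}k_j$. It is a nonnegative Hermitian matrix field times a scalar measure. The left-hand side above is real, so only the real part of this matrix contributes. Diagonalizing the real part defines $\pi$.

\begin{proposition}[Backreaction in the gauge]\label{prop:limit}
There are a subsequence and a radiation tensor $\sft$ for $\hat g$ on $B_{1/4}$ such that
\begin{equation}\label{eq:limit}
\lim_{j\to\infty}\int F(\hat g_j)\,\Ric_{\hat g_j}\cdot\varphi\dd\vol_{\hat g_j}=\langle\Ric_{\hat g},F(\hat g)\,\varphi\rangle-\sft(F(\hat g)\,\varphi)
\end{equation}
for every smooth scalar function $F$ on the Lorentzian matrices near $\eta$ and every test field $\varphi$ supported in $B_{1/4}$.

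Moreover, $\sft=0$ if and only if $\hat g_j\to\hat g$ in $H^1_\loc(B_{1/4})$ along this subsequence. If $n=3$, then $\sft=0$.
\end{proposition}

\begin{proof}
We drop the hats. Set $h_j:=g_j-g$ and $k_j:=\chi h_j$, where $\chi\in C^\infty_{\mathrm c}(B_{1/2})$ equals $1$ on $B_{1/4}$. Let $\pi$ be the measure from Lemma \ref{lem:H}, restricted to $x\in B_{1/4}$. In this proof, $o(1)$ denotes terms tending to zero in $L^2$. By uniform convergence and \eqref{eq:bound},
\begin{equation}\label{eq:Pexp}
P(g_j,\partial g_j)=P(g,\partial g)+P(g,\partial h_j)+o(1).
\end{equation}

\emph{Step 1. Support of $\pi$.} We claim that $\sigma^\circ_{g(x)}(\zeta)H=0$ holds $\pi$-a.e. Fix $b$ and a component $s$, and set $u_j:=b(D)k_j^s$. Then $u_j\rightharpoonup0$ in $H^1$. Since $k_j\to0$ in $C^{0,\alpha/2}$, \eqref{eq:CZ} shows that $u_j\to0$ uniformly. For a smooth test field $\varphi$ supported in $B_{1/4}$, let
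\[
\psi_j:=u_j\,\Big[\varphi-\frac1n\,(g_j\cdot\varphi)\,g_j^{-1}\Big].
\]
By \eqref{eq:bound}, both
\[
\calR_{g_j}(\psi_j)=\int u_j\,\Ric^\circ_{g_j}\cdot\varphi\dd x\qquad\text{and}\qquad\int Q(g_j,\partial g_j)\cdot\psi_j\dd x
\]
tend to zero. By \eqref{eq:weak}, so does $\int P^\kappa(g_j,\partial g_j)\cdot\partial_\kappa\psi_j\dd x$. Moreover,
\[
\partial_\kappa\psi_j=\partial_\kappa u_j\,\Big[\varphi-\frac1n\,(g\cdot\varphi)\,g^{-1}\Big]+o(1).
\]
We insert this and \eqref{eq:Pexp}. The term $P(g,\partial g)$ does not contribute, as $\partial u_j\rightharpoonup0$. Thus Lemma \ref{lem:H} gives
\[
\int b(\zeta)\,H^s\;\sigma^\circ_{g(x)}(\zeta)H\cdot\varphi(x)\dd\pi=0.
\]
By approximation, this holds for continuous $\varphi$. Each entry of $\sigma^\circ_{g(x)}(\zeta)H$ is a finite sum of terms $\zeta_\kappa\zeta_\lambda H^s$ times continuous functions of $x$. Summing suitable instances of the last identity, we obtain
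\[
\int f(x)\,\vert\sigma^\circ_{g(x)}(\zeta)H\vert^2\dd\pi=0
\]
for all $f\in C_{\mathrm c}(B_{1/4})$. This proves the claim. In particular, Lemma \ref{lem:alg} applies $\pi$-a.e.

\emph{Step 2. Passage to the limit.} Let $\psi_j:=F(g_j)\,\varphi$ and $\psi:=F(g)\,\varphi$. Then $\psi_j\to\psi$ uniformly and
\[
\partial_\kappa\psi_j=\partial_\kappa\psi+\big[\partial_GF(g)\,\partial_\kappa h_j\big]\,\varphi+o(1).
\]
We expand both terms in \eqref{eq:weak}. Terms linear in $\partial h_j$ tend to zero, and the quadratic ones are given by Lemma \ref{lem:H} with $b=1$. Hence
\[
\lim_{j\to\infty}\calR_{g_j}(\psi_j)=\calR_g(\psi)+\int\Big[-\big[\partial_GF(g)H\big]\,\sigma_g(\zeta)H\cdot\varphi+q_g(\zeta,H)\cdot\psi\Big]\dd\pi.
\]
By Lemma \ref{lem:alg}, the integrand equals $-e_g(\zeta,H)\,\psi^{\mu\nu}\zeta_\mu\zeta_\nu$. Let $\frm$ be the image of the nonnegative measure $\vert\!\det g\vert^{1/2}\,e\,\pi$ under $(x,\zeta,H)\mapsto(x,\zeta)$. It is concentrated on null covectors, and it vanishes if $n=3$. Define $\sft$ by \eqref{eq:rad}. Replacing $F(G)$ by $\vert\!\det G\vert^{1/2}F(G)$ yields \eqref{eq:limit}.

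\emph{Step 3. Strong convergence.} By Lemma \ref{lem:H}, convergence in $H^1_\loc(B_{1/4})$ is equivalent to $\pi=0$, and this implies $\sft=0$. Conversely, if $\sft=0$, then $\frm=0$, so $e=0$ holds $\pi$-a.e. Subtracting the gauge conditions for $g_j$ and $g$ gives
\[
\partial_Ga^\kappa(g,\omega^i)\,\partial_\kappa h_j=o(1).
\]
By Lemma \ref{lem:H}, $\gamma^i_g(\zeta)H=0$ holds $\pi$-a.e. Since $\vert H\vert=1$, Lemma \ref{lem:alg}\ref{A3} forces $\pi=0$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:back} and \ref{thm:closed}}

\begin{proof}[Proof of Theorem \ref{thm:back} and Corollary \ref{cor:vac}]
The bound on $\Ric^\circ_{g_j}$ in $L^1_\loc$ follows from \eqref{eq:bound}. We cover $M$ by countably many sets $U=\Phi^{-1}(B_{1/4})$ and pass to a diagonal subsequence. Radiation tensors transform into radiation tensors under $C^1$-changes of coordinates, and they can be patched by a partition of unity. It thus suffices to work in one such set.

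For a smooth test field $\varphi$ on $B_{1/4}$, the field $\varphi-(\hat g_j\cdot\varphi)\,\hat g_j^{-1}/n$ is a finite sum of terms to which \eqref{eq:limit} applies. As $\sft$ is trace-free, we obtain \eqref{eq:tf} for $\hat g_j$, $\hat g$, and smooth $\varphi$. By \eqref{eq:bound}, $\Ric^\circ_{\hat g}$ is then a Radon measure and the identity extends to continuous $\varphi$. If $\varphi$ is continuous with compact support in $U$, then $(\Phi_j)_*\varphi\to\Phi_*\varphi$ uniformly. Using \eqref{eq:bound} once more, we obtain \eqref{eq:tf}.

In the same way, \eqref{eq:limit} applied to $f\,\hat g_j^{-1}$ gives \eqref{eq:scal} for $\hat g_j$, $\hat g$, and $f\in C^1_{\mathrm c}(B_{1/4})$. By \eqref{eq:weak} and \eqref{eq:bound}, the integrals in question are bounded by $C\Vert f\Vert_{C^1}$. For $f\in C^1_{\mathrm c}(U)$ we have $f\circ\Phi_j^{-1}\to f\circ\Phi^{-1}$ in $C^1$, so \eqref{eq:scal} follows.

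For a $g_j$-unit timelike vector $X$, the weak and the strong energy condition read
\[
\Ric^\circ_{g_j}(X,X)+\Big[\frac12-\frac1n\Big]R_{g_j}\geq\Lambda\qquad\text{and}\qquad\Ric^\circ_{g_j}(X,X)-\frac1n\,R_{g_j}\geq-\frac{2\Lambda}{n-2},
\]
respectively. We may choose $X$ locally bounded, uniformly in $j$. Under either condition, one of the two parts $R_{g_j}^\pm$ is therefore bounded in $L^1_\loc$. By \eqref{eq:scal}, so is the other.

If $(R_{g_j})$ is bounded in $L^1_\loc$, then \eqref{eq:scal} holds in the sense of measures. Since $g_j\to g$ locally uniformly and $\Ein=\Ric^\circ+(1/n-1/2)\,R\,g$, the last claim of the theorem follows. The corollary is the case $\Ric_{g_j}=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
The sequence is admissible because $\frn_{g_j}=0$. The claim is local and invariant, so we work in the setting of Proposition \ref{prop:limit} and drop the hats.

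Consider the dominant energy condition, and let $f$, $X$, and $X'$ be as in \S\ref{sub:weak}. The matrix $I_j:=E(g_j)E(g)^{-1}$ is a linear isometry from $g$ to $g_j$ at each point. Hence $I_jX$ and $I_jX'$ lie in the same half of the closed light cone of $g_j$, and
\[
\int f\,(\Ein_{g_j}+\Lambda g_j)(I_jX,I_jX')\dd\vol_{g_j}\geq0.
\]
The term containing $\Lambda$ converges by uniform convergence. The other term is a finite sum of integrals as in \eqref{eq:limit}, because $C^0\cap H^1$ is an algebra. Let $\varphi$ be the symmetric part of $fX\otimes X'$. As $\sft$ is trace-free, we obtain in the limit
\[
\langle\Ein_g+\Lambda g,\varphi\rangle\geq\sft(\varphi)=\int f\,\zeta(X)\,\zeta(X')\dd\frm\geq0.
\]
The last inequality holds because a null covector has one sign on each half of the closed light cone.

The weak energy condition is the case $X'=X$. For the strong and the null energy condition, we argue in the same way with $\Ric$ in place of $\Ein$, noting that $I_j$ preserves null vectors.
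\end{proof}

\section{Sharpness}

\subsection{Proof of Theorem \ref{thm:conv}}
We use concentrated packets of the classical high-frequency waves \cite{Is,CB}.

\emph{Step 1. One packet.} Let $\zeta_0$ be a null covector at $x_0$ with $\vert\zeta_0\vert=1$, and let $m>0$. Near $x_0$, the method of characteristics gives a smooth function $u$ with null differential and $\rmd u(x_0)=\zeta_0$. Since $n\geq4$, there are smooth orthonormal spacelike one-forms $\vartheta^1$ and $\vartheta^2$ orthogonal to $\rmd u$. Their Euclidean norms at $x_0$ can be chosen bounded, locally uniformly in $x_0$. Set
\[
H:=2\,(\vartheta^1\otimes\vartheta^1-\vartheta^2\otimes\vartheta^2).
\]
By \eqref{eq:sigma} and Lemma \ref{lem:alg}, $\sigma_g(\rmd u)H=0$ and $q_g(\rmd u,H)=-2\dd u\otimes\rmd u$.

Fix a nonzero $\chi\in C^\infty_{\mathrm c}(B_1)$. For small $r>0$, let $\phi$ be a multiple of $\chi((\cdot-x_0)/r)$ with $\int\phi^2\dd\vol_g=m$. For small $\delta>0$, let
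\[
h:=\delta\,\phi\,\sin(u/\delta)\,H.
\]
For fixed $r$, we have $h\to0$ in $C^{0,\alpha}$ as $\delta\to0$. The term of order $1/\delta$ in $\Ric_{g+h}$ is a multiple of $\sigma_g(\rmd u)H$ and thus vanishes. Consequently, on $B_r(x_0)$,
\begin{equation}\label{eq:packet}
\vert\Ric_{g+h}-\Ric_g\vert\leq C_0\,\phi^2+C_1\,\big[\vert\phi\vert+\vert\partial\phi\vert\big]+C_2\,\delta.
\end{equation}
Here $C_0$ is locally bounded in $x_0$ for small $r$, the constant $C_1$ does not depend on $r$ or $\delta$, and $C_2$ does not depend on $\delta$.

As $\delta\to0$, the field $P(g+h,\partial g+\partial h)$ converges weakly to $P(g,\partial g)$. Since $\cos^2(u/\delta)\rightharpoonup1/2$, the field $Q(g+h,\partial g+\partial h)$ converges weakly to $Q(g,\partial g)-\phi^2\dd u\otimes\rmd u$. By \eqref{eq:packet}, it follows that $\Ein_{g+h}\vol_{g+h}$ converges weakly to
\[
(\Ein_g-\phi^2\dd u\otimes\rmd u)\,\vol_g.
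\]

As $r\to0$, the measure $\phi^2\dd u\otimes\rmd u\,\vol_g$ converges to $m\,\zeta_0\otimes\zeta_0$ times the Dirac mass at $x_0$. The integral of $\vert\phi\vert+\vert\partial\phi\vert$ is of order $r^{n/2-1}$ and tends to zero.

\emph{Step 2. Superposition.} Let $\frm$ represent $\sft$. Choose finite sums $\frm_j$ of weighted Dirac masses, over distinct base points, that converge vaguely to $\frm$. Their masses are then locally bounded. Fix a countable set of test fields that is dense among the continuous ones, with control of supports.

Let $g_j$ be the sum of $g$ and one packet for each atom of $\frm_j$, the packets having disjoint supports of radius at most $1/j$. By Step 1, we can choose first the radii and then the parameters $\delta$ so small that the following hold.
\begin{enumerate}[label=(\alph*)]
\item The metric $g_j$ is Lorentzian and $\Vert g_j-g\Vert_{C^{0,\alpha}}\leq1/j$.
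\item The integrals of the last two terms in \eqref{eq:packet}, summed over all packets, are at most $1/j$.
\item On each of the first $j$ test fields, $\Ein_g\vol_g-\Ein_{g_j}\vol_{g_j}$ differs by at most $1/j$ from the radiation tensor defined by $\frm_j$.
\end{enumerate}
By \eqref{eq:packet} and (b), $(\Ric_{g_j})$ is bounded in $L^1_\loc$. With (a), the sequence is admissible, and (c) gives the claimed limit.\qed

\subsection{Failure of the estimate under uniform convergence}
Geroch--Traschen \cite{GT} observed that cosmic strings lie outside their class. Smoothed strings show that some quantitative continuity is needed in Theorem \ref{thm:est}.

\begin{proposition}[Thin strings]\label{prop:cone}
There are smooth metrics $g_j$ on $\R^n$ that obey the null energy condition and converge uniformly to $\eta$, such that
\[
\int_{\Phi_j(B_1)}\vert\partial\,(\Phi_j)_*g_j\vert^2\dd x\to\infty
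\]
for every uniformly bi-Lipschitz sequence of smooth charts $\Phi_j$ on $B_1$.
\end{proposition}

\begin{proof}
Let $j\geq2$ and $\rho_j:=\exp(-j^3)$. Choose a smooth concave function $f_j$ on $[0,\infty)$ with $f_j(\rho)=\rho$ near $0$ and $f_j'=1-1/j$ on $[\rho_j,\infty)$. Let $g_j$ be the product of $(n-2)$-dimensional Minkowski spacetime with the surface $\rmd\rho^2+f_j(\rho)^2\dd\theta^2$, written in Cartesian coordinates. The surface has nonnegative curvature, so the null energy condition holds. Moreover, $\vert g_j-\eta\vert\leq C/j$.

The holonomy around a circle of radius $\rho\geq\rho_j$ about the axis is a rotation by $2\pi/j$. In the chart $\Phi_j$, the equation of parallel transport thus forces the integral of $\vert\partial\,(\Phi_j)_*g_j\vert$ along the image of this circle to be at least $c/j$. By the Cauchy--Schwarz inequality, the integral of its square is at least $c/(j^2\rho)$. Integrating over $\rho\in[\rho_j,1/2]$ and over the remaining variables gives the lower bound $c\,j^{-2}\log(1/(2\rho_j))$, which tends to infinity.
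\end{proof}

\end{document}
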